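# Proper holomorphic maps into balls with prescribed finite boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let n ≥ 2 and let s > 0 be a non-integer. We show that every smooth strictly pseudoconvex domain in a Stein manifold of dimension n embeds properly and holomorphically into a ball of dimension at most $C_n(1+s)^n$, by a map that is $C^s$ up to the boundary and is no smoother near any boundary point. In particular, no finite boundary regularity independent of the codimension forces a proper holomorphic map between balls to be rational.

## 1. Introduction

Throughout, $n\ge2$ and $\mathbb B^N$ is the unit ball of $\mathbb C^N$. A *smooth strictly pseudoconvex domain* is a relatively compact strictly pseudoconvex domain with $C^\infty$ boundary in a Stein manifold.

### Previous results

**Rationality.** Forstnerič [F2] proved that a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ of class $C^{N-n+1}$ up to the boundary is rational. Berhanu and Xiao [BX] proved that a $C^{N-n+1}$ CR map between smooth strictly pseudoconvex hypersurfaces of $\mathbb C^n$ and $\mathbb C^N$ is $C^\infty$ on a dense open set. Continuity does not suffice for rationality, even for $N=n+1$ (Dor [Do]; see also Hakim [Ha]). This leaves a well-known question.

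> **Question 1.** Is there a finite $k$ independent of $N$, for instance $k=2$, such that every proper holomorphic map $\mathbb B^n\to\mathbb B^N$ of class $C^k(\overline{\mathbb B^n})$ is rational?

There are positive results in small codimension. Class $C^2$ suffices for $N\le 2n-2$ (Huang [Hu]) and for $N=2n-1$, $n\ge3$ (Huang–Ji [HJ]). Class $C^3$ suffices for $N<n(n+1)/2$ (Huang–Ji–Xu [HJX]). For general $N$, Forstnerič's hypothesis is still the one in use; see [HYY]. To my knowledge, no non-rational example of class $C^1$ was known.

**Embeddings.** Forstnerič [F1] and Løw [Lø] embedded strictly pseudoconvex domains properly into balls, and continuity up to the boundary can be achieved [Lø]. In general $C^\infty$ boundary regularity is impossible [F1]. The known smooth embedding theorems for general domains relax the target, to a strongly convex domain (Fornæss [Fo]) or, for the boundary, to a small perturbation of a sphere (Herrmann–Hsiao–Marinescu–Shen [HHMS]).

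> **Question 2.** Given a finite $k\ge1$, does every smooth strictly pseudoconvex domain have a proper holomorphic embedding into some ball that is $C^k$ up to the boundary?

### New results

The answer to Question 1 is no, and the answer to Question 2 is yes.

Let $s>0$ be a non-integer. A map on $\overline\Omega$ is *of exact class $C^s$* if it lies in the Hölder space $C^s(\overline\Omega)$ and, for every $s'>s$, it is not $C^{s'}$ on any neighbourhood in $\overline\Omega$ of any boundary point.

**Theorem 1.** *There is a constant $C_n$, depending only on $n$, with the following property. Let $\Omega$ be a smooth strictly pseudoconvex domain of dimension $n$, let $\phi\in C^\infty(\partial\Omega)$ be positive, let $s>0$ be a non-integer, and let $N\ge C_n(1+s)^n$. Then there is a map $F:\overline\Omega\to\mathbb C^N$, holomorphic in $\Omega$ and of exact class $C^s$, such that $|F|^2=\phi$ on $\partial\Omega$.*

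**Theorem 2.** *With a larger $C_n$, and with $\Omega,s,N$ as above, there is a proper holomorphic embedding $\Omega\to\mathbb B^N$ of exact class $C^s$. Its boundary value is a CR map into the sphere that is $C^\infty$ on no nonempty open set. For $\Omega=\mathbb B^n$ the embedding is not rational.*

Let $k(n,N)$ be the least integer $k$ such that all proper holomorphic maps $\mathbb B^n\to\mathbb B^N$ of class $C^k(\overline{\mathbb B^n})$ are rational. Let $N(n,k)$ be the least $N$ such that every smooth strictly pseudoconvex domain of dimension $n$ has a proper holomorphic embedding into $\mathbb B^N$ that is $C^k$ up to the boundary.

**Theorem 3.** *There are $c_n,C_n>0$ such that, for all $N>n$ and $k\ge1$,*
$$c_nN^{1/n}\le k(n,N)\le N-n+1,\qquad c_nk^{n-1}\le N(n,k)\le C_nk^n .$$

The lower bound for $k(n,N)$ and the upper bound for $N(n,k)$ are the new assertions. The upper bound for $k(n,N)$ is [F2]. The lower bound for $N(n,k)$ is a jet count of the kind used in [F1]. It shows that the exponent $n$ in Theorem 2 is within one of optimal. I do not determine the exact growth of either quantity.

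### Method

The starting point is the semi-classical Bergman kernel of Hsiao and Marinescu [HM]. They show that restricting a Toeplitz operator to frequencies comparable to $\lambda^2$ gives a kernel of the form $\int e^{i\lambda^2t\Phi(z,y)}a(z,y,t,\lambda)\,dt$, with $t$ in a compact subset of $(0,\infty)$. Such a kernel is negligible in the interior and has a universal leading term on the boundary diagonal.

The integration in $t$ also localizes the kernel to distance $\lambda^{-2}$ in the Reeb direction, whereas a single exponential peak function has width $\lambda^{-1}$ there. This permits an iteration whose frequencies grow only geometrically. We need uniform control of constants, so we use explicit kernels of this form and prove their properties directly.

The iteration follows the pattern of Nash [Na] and Källén [Kä]: each step adds a high-frequency correction that is nearly orthogonal to the current map. Giving orthogonal directions to nearby peaks goes back to [F1, Lø]. Completing a sum of Hermitian squares to get a proper map is in the spirit of Catlin and D'Angelo [CD].

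Two further devices give high regularity. The current error is cancelled to high order, by writing its Taylor polynomials as Hermitian forms. Each local correction is made orthogonal to an entire high-order jet of the current map.

### Conventions

Fix $\Omega$, $X=\partial\Omega$ and $\phi$. The construction has an integer parameter $m\ge2n+1$, a small parameter $\varepsilon$, and a large parameter $\lambda$.

**The letter $C$ denotes constants that depend only on $n$.** They may change from line to line. Constants $c>0$, and the bounds implicit in $O(\cdot)$, $o(1)$ and $\asymp$, may depend on $\Omega,\phi,m,\varepsilon$, but are uniform in the points involved. Statements involving $\lambda$ are asserted for $\lambda\ge\lambda_*(\Omega,\phi,m,\varepsilon)$. This threshold never depends on the functions being estimated.

## 2. Boundary geometry

We use Fornæss's embedding theorem [Fo] in the following form. A neighbourhood $U_0$ of $\overline\Omega$ can be realized as a complex submanifold of an open subset of some $\mathbb C^\nu$, so that $\Omega$ and $X$ are the intersections of $U_0$ with a smooth bounded strongly convex domain and with its boundary. The second intersection is transversal.

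Let $\rho$ be a defining function of the convex domain with positive definite real Hessian. After shrinking $U_0$, we may assume that it is bounded and that $U=\{z\in U_0:\rho(z)<t_0\}$ is relatively compact in $U_0$ for all small $t_0>0$.

On $\mathbb C^{n-1}\times\mathbb C$, and on its subset $\mathbb C^{n-1}\times\mathbb R$, put
$$\|(\zeta,w)\|=\max(|\zeta|,|w|^{1/2}),\qquad \delta_\lambda(\zeta,w)=(\lambda\zeta,\lambda^2w).$$
*Weighted degree* refers to these dilations.

**Lemma 4.** *For small $t_0$ there are holomorphic maps $Z_y=(\zeta_y,W_y):U\to\mathbb C^{n-1}\times\mathbb C$, Borel in $y\in X$, with the following properties. Each $Z_y$ is a chart near $y$, with uniform bounds on the derivatives of $Z_y$ and of its local inverse, and $|Z_y(z)|\asymp|z-y|$ on $U$. Moreover*
$$\operatorname{Re}W_y(z)\ge-\rho(z)+c|z-y|^2,\tag{1}$$
$$\rho=-\operatorname{Re}W_y+|\zeta_y|^2+O(\|Z_y\|^3).\tag{2}$$
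*If $x,y\in X$, $z\in U$, and both $Z_x(z)=(\zeta,w)$ and $Z_x(y)=(\zeta',w')$ have norm $\|\cdot\|$ at most $r$, with $r$ small, then*
$$W_y(z)=w+\overline{w'}-2\langle\zeta,\zeta'\rangle+O(r^3),\qquad|\zeta_y(z)|=|\zeta-\zeta'|+O(r^2).\tag{3}$$

*Proof.* Put
$$\ell_y(z)=-2\sum\rho_i(y)(z_i-y_i),\quad Q_y(v)=\sum\rho_{ij}(y)v_iv_j,\quad L_y(v,v')=\sum\rho_{i\bar j}(y)v_i\overline{v'_j},$$
and write $L_y(v)=L_y(v,v)$. Strong convexity gives $c>0$ with
$$\rho(z)+\operatorname{Re}\ell_y(z)\ge2c|z-y|^2,\qquad L_y(v)-|Q_y(v)|\ge2c|v|^2 .$$
For a large constant $t$ define
$$W_y(z)=\ell_y(z)-\frac{Q_y(z-y)}{1+t\ell_y(z)} .$$
If $t_0\le1/(2t)$, then on $U$ we have $|1+t\ell_y|\ge\frac12+2ct|z-y|^2$ and $|t\ell_y|\le|1+t\ell_y|$. Taylor's formula gives
$$\rho+\operatorname{Re}W_y=L_y(z-y)+\operatorname{Re}\frac{t\ell_y\,Q_y(z-y)}{1+t\ell_y}+O(|z-y|^3),$$
with remainder independent of $t$. This proves (1) for $|z-y|$ below a radius independent of $t$. Beyond that radius $W_y-\ell_y=O(1/t)$, so (1) holds there too if $t$ is large. Fix such a $t$. In an ambient neighbourhood of $y$ we now have
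$$\rho=-\operatorname{Re}W_y+L_y(z-y)+O(|z-y|^3).\tag{2'}$$

Choose an $L_y$-orthonormal basis $\mathbf e_i(y)$ of the complex tangent space of $X$ at $y$, Borel in $y$. Set $\zeta_y(z)=(L_y(z-y,\mathbf e_i(y)))_i$. By transversality, $Z_y$ is a chart of $U_0$ at $y$. The bounds are uniform because the bundle of these bases is compact. Thus $|Z_y(z)|\asymp|z-y|$ near $y$. By (1) this holds on all of $U$ once $t_0$ is small.

We have $z-y=\sum\zeta_{y,i}(z)\mathbf e_i(y)+O(\|Z_y(z)\|^2)$, so (2′) implies (2).

For (3), consider the holomorphic function
$$z\mapsto W_y(z)-W_y(x)-W_x(z)-2L_x(z-x,x-y).$$
It vanishes at $x$. By (2′), its real part is $O(r^3)$ on ambient balls of radius $O(r)$ about $x$. By the Borel–Carathéodory inequality, the function itself is $O(r^3)$ on such balls. Hence
$$W_y(z)=W_y(x)+w-2\langle\zeta,\zeta'\rangle+O(r^3).$$
Taking $z=y$ and using (2) gives $W_y(x)=2|\zeta'|^2-w'+O(r^3)=\overline{w'}+O(r^3)$. This proves the first formula.

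Finally, $|\zeta_y(z)|$ is the $L_y$-norm of the $L_y$-orthogonal projection of $z-y$ to the complex tangent space at $y$. Replacing this norm and projection by those at $x$ changes it by $O(r^2)$ and gives $|\zeta-\zeta'|$. ∎

Put $\xi_y=(\zeta_y,\operatorname{Im}W_y)|_X$ and $Z_y^\lambda=\delta_\lambda Z_y$. In the chart $Z_y$, the hypersurface $X$ is a graph $\operatorname{Re}w=h_y(\zeta,\operatorname{Im}w)$. By (2) and Taylor's formula, as $\lambda\to\infty$,
$$\lambda^2h_y(\zeta/\lambda,u/\lambda^2)\to|\zeta|^2\quad\text{in }C^\infty_{\rm loc},\text{ uniformly in }y.\tag{4}$$

Let $\mu$ be the smooth measure on $X$ whose density in the chart $\xi_y$ equals $1$ at $y$, for every $y$. It does not depend on the choice of bases. Let $b$ be a positive continuous function on $\overline U$ with $b^2=\phi$ on $X$.

For a small $r_0=r_0(\Omega,\phi)$, and for $z\in U$, $y\in X$, $r\le r_0$, define
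$$d(z,y)=\min(r_0,\|Z_y(z)\|),\qquad\Delta(y,r)=\{z\in U:d(z,y)<r\}.$$
For $r_0$ small enough, $Z_y$ maps $\Delta(y,r)$ biholomorphically onto $\{\|Z\|<r\}$, we have $\|Z_y\|\le2\|\xi_y\|$ on $X\cap\Delta(y,r_0)$, and
$$C^{-1}r^{2n}\le\mu(X\cap\Delta(y,r))\le Cr^{2n},\qquad\tfrac12\le b/b(y)\le2\ \text{ on }\Delta(y,r_0).\tag{5}$$
Shrinking $r_0$ further, we also have, for all $x,y\in X$ and $z\in U$,
$$d(z,y)\le3\max(d(z,x),d(y,x)),\qquad d(y,x)\le3\max(d(z,x),d(z,y)),\tag{6}$$
$$d(z,y)^2\le2|W_y(z)|+2\max(\rho(z),0).\tag{7}$$

To prove (6), we may assume that the relevant maximum $\sigma$ is less than $r_0$. The first inequality then follows directly from (3). For the second, $r=\|Z_x(y)\|$ is small with $r_0$, and we may assume $r\ge\sigma$. Then (3) gives $|\zeta'|\le2\sigma+O(r^2)$ and $|w'|\le6\sigma^2+O(r^3)$, so $r\le3\sigma$.

Inequality (7) follows from (2) when $\|Z_y(z)\|$ is below a radius independent of $r_0$. Beyond that radius, (1) bounds its right side below by a positive constant, which exceeds $r_0^2$ when $r_0$ is small.

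Now set
$$\Omega_\lambda=\{z\in U:\rho(z)<3\lambda^{-2}\},\qquad\omega_y(z)=1+\lambda d(z,y).$$
By (2), $\Delta(y,1/\lambda)\subset\Omega_\lambda$. By (6), $d(x,y)\le3d(y,x)$ on $X$. By (5) and (6), for large $\lambda$,
$$\omega_y(z')\le9\,\omega_y(z)\,\omega_x(z)\,\omega_x(z'),\qquad\big(b(z)/b(y)\big)^{\pm1}\le2\omega_y(z).\tag{8}$$

Choose a maximal set $\mathcal P\subset X$ such that $d(p,q)\ge1/\lambda$ for all ordered pairs of distinct points. By (6), the sets $\Delta(p,1/(3\lambda))$ are disjoint and the sets $\Delta(p,3/\lambda)$ cover $X$. Partition $X$ into Borel sets $X_p\subset\Delta(p,3/\lambda)$. Then $\lambda^{2n}\mu(X_p)\le C$, and $\omega_p\le36\,\omega_y$ for $y\in X_p$.

For $z\in U$ and $1\le S\le r_0\lambda/9$ we have
$$\#\{p\in\mathcal P:d(z,p)<S/\lambda\}\le CS^{2n}.\tag{9}$$
Indeed, if $p_0$ is one of these points, the corresponding disjoint sets all lie in $\Delta(p_0,9S/\lambda)$, and (5) applies.

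There are $O(\lambda^{2n})$ points in $\mathcal P$ altogether. Those with $d(z,p)\ge r_0/18$ therefore contribute $O(\lambda^{-1})$ to the sum below. Dyadic summation over the others gives
$$\sum_{p}\omega_p(z)^{-2n-1}\le C,\qquad\text{and hence}\qquad\lambda^{2n}\int_X\omega_y(z)^{-2n-1}d\mu(y)\le C.\tag{10}$$

## 3. Kernels with a frequency window

Define
$$\psi(w)=\int_1^2e^{-tw}dt,\qquad\Psi_y(z)=\psi(\lambda^2W_y(z))^{4m}.$$
Thus $\Psi_y=\int e^{-\lambda^2tW_y}\chi(t)\,dt$, where $\chi$ is supported in $[4m,8m]$. This is our model of the kernel in [HM].

Let $v(Z)$ be the vector of all monomials $Z^\alpha$, $|\alpha|\le m$, multiplied by the square roots of the multinomial coefficients so that $|v(Z)|^2=(1+|Z|^2)^m$. Put
$$v_y=v\circ Z_y^\lambda,\qquad\kappa=\exp\big(m\lambda^2\min(\rho,0)\big)\le1 .$$

**Lemma 5.** *On $\Omega_\lambda$,*
$$|\Psi_y|\le C^m\kappa\,\omega_y^{-8m},\qquad|v_y|\le\omega_y^{3m}.\tag{11}$$
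*There are numbers $I_0,I_1$, depending only on $n$ and $m$, with $C^{-m}\le I_0\le I_1\le C^m$, such that uniformly in $x\in X$, as $\lambda\to\infty$,*
$$\lambda^{2n}\!\int_X|\Psi_y(x)|^2d\mu(y)\to I_0,\qquad\lambda^{2n}\!\int_X|\Psi_y(x)|^2|v_y(x)|^2\phi(y)\,d\mu(y)\to I_1\phi(x).\tag{12}$$

*Proof.* For $\operatorname{Re}w\ge-3$ we have $|\psi(w)|\le Ce^{-\operatorname{Re}w}/(1+|w|)$. Together with (1) and (7), this gives the first bound.

Next, $|v_y|\le(1+\lambda\|Z_y\|)^{2m}$. This equals $\omega_y^{2m}$ where $d<r_0$. Elsewhere it is $O(\lambda^{2m})\le(\lambda r_0)^{3m}$. This proves (11).

By (10) and (11), the part of either integral in (12) where $d(y,x)\ge S/\lambda$ is $O(1/S)$. On the rest, use the coordinates $(\eta,u)=\delta_\lambda\xi_x(y)$. By (3) and (4), uniformly on bounded sets,
$$\lambda^2W_y(x)\to|\eta|^2-iu,\qquad\lambda|\zeta_y(x)|\to|\eta|,\qquad\lambda^{2n}d\mu\to d\eta\,du .$$
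Hence (12) holds with
$$I_j=\int_{\mathbb C^{n-1}\times\mathbb R}|\psi(|\eta|^2-iu)|^{8m}(1+|\eta|^2+|\eta|^4+u^2)^{jm}\,d\eta\,du .$$
The integrand is at most $C^m(1+|\eta|^2+|u|)^{-6m}$. It is at least $2^{-8m}$ on a fixed neighbourhood of $0$. ∎

## 4. Taylor seminorms

For $f\in C^\infty(X)$, take the terms of weighted degree less than $m$ in the Taylor series of $f$ at $y$ in the chart $\xi_y$. Let $T_yf$ be this polynomial evaluated at $\xi_y$. It is a function on all of $X$.

For a holomorphic map $F:U\to\mathbb C^N$, define $T_yF$ on $U$ in the same way, using $Z_y$. Its values lie in the span of at most $m^n$ Taylor coefficients.

Put $\|f\|_\phi=\sup_X|f|/\phi$. Let $[f]$ and $[F]_\lambda$ be the least constants such that
$$|f(x)-T_yf(x)|\le[f]\,\phi(y)\,d(x,y)^m\qquad(x,y\in X),$$
$$|F(z)-T_yF(z)|\le[F]_\lambda\,b(y)\,d(z,y)^m\qquad(z\in\Omega_\lambda,\ y\in X).$$
These are seminorms, and $[F]_\lambda$ is nonincreasing in $\lambda$. Taylor's formula shows that $[f]<\infty$.

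**Lemma 6.**

(a) *If $G:U\to\mathbb C^N$ is holomorphic and $|G|\le b$ on $\Omega_\lambda$, then $[G]_\lambda\le(C\lambda)^m$.*

(b) *Let $H(z,z')$ be holomorphic in $z\in U$ and antiholomorphic in $z'\in U$. Suppose that $|H|\le\phi(y)$ on $\Delta(y,1/\lambda)^2$ for every $y\in X$. Then $f(x)=H(x,x)$ satisfies $[f]\le(C\lambda)^m$.*

(c) *For real $f\in C^\infty(X)$ there are Hermitian matrices $A_y$, Borel in $y$, such that*
$$T_yf=\phi(y)\langle A_yv_y,v_y\rangle\ \text{ on }X,\qquad\|A_y\|_{\rm op}\le C^m\big(\|f\|_\phi+\lambda^{-m}[f]\big).$$

*Proof.* We use the weighted Cauchy estimate. If a holomorphic map $g$ with values in a Hilbert space is bounded by $1$ on $\{\|Z\|<1\}$, then its part of weighted degree $l$ satisfies $|g_l(Z)|\le\|Z\|^l$ for all $Z$. This is Cauchy's estimate for $t\mapsto g(t\zeta,t^2w)$.

(a) Apply this to $G/(2b(y))$ in the chart $Z_y^\lambda$. Where $\lambda d(z,y)<1/2$, summing over $l\ge m$ gives the required bound.

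Where $\lambda d(z,y)\ge1/2$, we estimate the two terms separately. By (8), $|G(z)|/b(y)\le2\omega_y(z)\le(C\lambda d(z,y))^m$. Also
$$|T_yG(z)|/b(y)\le C^m(\lambda\|Z_y(z)\|)^{m-1}\le(C\lambda d(z,y))^m.$$
When $d(z,y)=r_0$, the last inequality uses $O(\lambda^{m-1})\le(\lambda r_0)^m$.

(b) In the chart $Z_y^\lambda$, write $H/\phi(y)=\widetilde H(Z,\overline{Z'})$. Then $\widetilde H$ is holomorphic and bounded by $1$ on $\{\|Z\|<1\}^2$.

For $\xi=(\zeta,u)$, put $\gamma(\xi)=(\zeta,|\zeta|^2+iu)$. This map commutes with the real dilations, and $\|\gamma(\xi)\|\le2^{1/4}\|\xi\|$. Apply the weighted Cauchy estimate in both variables. It shows that, on $\{\|\xi\|\le1/2\}$, the function $f^0=\widetilde H(\gamma,\bar\gamma)$ is a sum of weighted homogeneous polynomials $f^0_l$ with $|f_l^0(\xi)|\le(2^{1/4}\|\xi\|)^l$.

Express $f/\phi(y)$ in the chart $\delta_\lambda\xi_y$. By (4) and the ordinary Cauchy estimates, it differs from $f^0$ by a function with $C^m$ norm $o(1)$ on $\{\|\xi\|\le1/2\}$, uniformly in $H$ and $y$. Hence its homogeneous Taylor parts of degree $l<m$ are bounded by $C^m\|\xi\|^l$. Its remainder is bounded by $C^m\|\xi\|^m$ on $\{\|\xi\|\le1/2\}$.

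Since $\|\xi_y\|\le\|Z_y\|$, this proves the estimate where $\lambda d(x,y)<1/2$. Elsewhere argue as in (a), using $|f(x)|/\phi(y)\le4\omega_y(x)^2$.

(c) Regard $T_yf/\phi(y)$ as a polynomial in $\xi=\delta_\lambda\xi_y$. On $\{\|\xi\|\le1\}$ it is bounded by $4\|f\|_\phi+(2/\lambda)^m[f]$. For a polynomial of degree at most $m$, the sum of the absolute values of the coefficients is at most $C^m$ times the supremum on a fixed cube. This follows by expanding in products of Chebyshev polynomials.

Substitute $\operatorname{Re}\zeta=(\zeta+\bar\zeta)/2$, $\operatorname{Im}\zeta=(\zeta-\bar\zeta)/(2i)$ and $u=(w-\bar w)/(2i)$. We obtain a Hermitian polynomial $\sum_{|\alpha|,|\beta|\le m}c_{\alpha\beta}Z^\alpha\bar Z^\beta$, with the same bound on $\sum|c_{\alpha\beta}|$. The weights in $v$ are at least $1$, so this defines the required matrix $A_y$. ∎

## 5. The inductive step

**Proposition 7.** *There is $K\ge3$, depending only on $n$, with the following property. Let $m\ge2n+1$, $0<\varepsilon\le1/K$, $N\ge K\varepsilon^{-4n}m^n$ and $\lambda\ge\lambda_*(\Omega,\phi,m,\varepsilon)$. Let $a>0$, let $F:U\to\mathbb C^N$ be holomorphic, and let $e\in C^\infty(X,\mathbb R)$. Assume*
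$$\|e\|_\phi\le a^2,\qquad[e]\le a^2(\varepsilon\lambda)^m,\qquad[F]_\lambda\le a(\varepsilon\lambda)^m.\tag{13}$$
*Then there are a holomorphic map $G:U\to\mathbb C^N$ and a number $\tau\in[3a^2,K^ma^2]$ such that, with $e'=e+|F+G|^2-|F|^2-\tau\phi$ on $X$:*

(i) $\|e'\|_\phi\le a^2(K\varepsilon)^m$, $\ [e']\le a^2(K\lambda)^m$, *and* $[F+G]_\lambda\le a(K\lambda)^m$;

(ii) $|G|\le K^ma\,\kappa\,b$ *on* $\Omega_\lambda$, *and* $|G|\ge ab$ *on* $X$;

(iii) *for $x\in X$, $z\in\Delta(x,1/\lambda)$ and $z'\in\Omega_\lambda$,*
$$|\langle G(z),F(z')\rangle|\le a^2(K\varepsilon)^m\phi(x)\,\omega_x(z')^m.$$

*Proof.* By homogeneity we may assume $a=1$. Put $R=1/\varepsilon\ge3$. The constant $K$ is chosen at the end, larger than the constants $C$ that occur.

**Step 1: a correction with values in a Hilbert space.** Apply Lemma 6(c) to $e$. It gives matrices $A_y$ with $\|A_y\|_{\rm op}\le\theta$, where $\theta\in[3,C^m]$ depends only on $n$ and $m$.

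Let $\mathcal H_p$ be the space of vector-valued $L^2$ functions on $(X_p,\lambda^{2n}\mu)$. Define a holomorphic map $\Gamma_p:U\to\mathcal H_p$ by
$$\Gamma_p(z)(y)=I_0^{-1/2}\,b(y)\,\Psi_y(z)\,(\theta\,\mathrm{Id}-A_y)^{1/2}v_y(z),\qquad y\in X_p .$$
By (8) and (11),
$$|\Gamma_p|\le C^m\kappa\,b\,\omega_p^{-4m}\quad\text{on }\Omega_\lambda.\tag{14}$$
With (10), this gives
$$\sum_p|\Gamma_p|\le C^m\kappa\,b\ \text{ on }\Omega_\lambda,\qquad\sum_{p:\,d(x,p)\ge R/\lambda}|\Gamma_p(x)|\le(C\varepsilon)^mb(x)\ \text{ for }x\in X.\tag{15}$$

For $x\in X$ we have
$$\sum_p|\Gamma_p(x)|^2=\frac{\lambda^{2n}}{I_0}\int_X|\Psi_y(x)|^2\Big(\theta\,\phi(y)|v_y(x)|^2-T_ye(x)\Big)\,d\mu(y).$$
By (13), $|T_ye(x)-e(x)|\le\varepsilon^m\phi(y)\omega_y(x)^m$. By (8), (10) and (11), replacing $T_ye(x)$ by $e(x)$ therefore changes the right side by at most $(C\varepsilon)^m\phi(x)$.

Put $\tau=\theta I_1/I_0\in[3,C^m]$. Using (12) and $|e|\le\phi$, we get for large $\lambda$
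$$\Big|\sum_p|\Gamma_p|^2+e-\tau\phi\Big|\le(C\varepsilon)^m\phi\quad\text{on }X.\tag{16}$$

**Step 2: reduction to finite rank.** If $z\in\Delta(p,2R/\lambda)$ and $y\in X_p$, then $\|Z_y^\lambda(z)\|\le6R$ by (6). Since $|\psi(w)|\le e^{2|w|}$ on $\mathbb C$, it follows that
$$|\Gamma_p|\le e^{CR^2m}b(p)\quad\text{on }\Delta(p,2R/\lambda).$$

Let $E_p\subset\mathcal H_p$ be the span of the Taylor coefficients of $\Gamma_p$ at $p$, in the chart $Z_p$, of weighted degree less than $D$. Then $\dim E_p\le D^n$. On $\Delta(p,R/\lambda)$, the weighted Cauchy estimate gives
$$\operatorname{dist}(\Gamma_p(z),E_p)\le2^{1-D}e^{CR^2m}b(p)\le\varepsilon^mb(p)$$
for a suitable integer $D\le CR^2m$.

Let $\pi_p$ be the orthogonal projection onto $E_p$. For $x\in X$, use the last bound for the at most $CR^{2n}$ points with $d(x,p)<R/\lambda$, and use (15) for the others. Since $m\ge2n$, we obtain
$$0\le\sum_p|\Gamma_p|^2-\sum_p|\pi_p\Gamma_p|^2=\sum_p\operatorname{dist}(\Gamma_p,E_p)^2\le(C\varepsilon)^m\phi\quad\text{on }X.\tag{17}$$

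**Step 3: placing the pieces in $\mathbb C^N$.** Call distinct points $p,q\in\mathcal P$ *neighbours* if $\Delta(p,R/\lambda)$ meets $\Delta(q,R/\lambda)$. By (6) and (9), each point has at most $CR^{2n}$ neighbours.

Order $\mathcal P$. Successively choose complex linear isometries $J_p:E_p\to\mathbb C^N$ whose images are orthogonal to

- all coefficients of $T_pF$, and
- $J_q(E_q)$ for every earlier neighbour $q$ of $p$.

This is possible when $N\ge m^n+(CR^{2n}+1)D^n$. That inequality follows from $N\ge K\varepsilon^{-4n}m^n$ if $K$ is large.

Set
$$G_p=J_p\pi_p\Gamma_p,\qquad G=\sum_pG_p .$$
Since $|G_p|\le|\Gamma_p|$, the upper bound in (ii) follows from (15).

The pieces belonging to neighbours are orthogonal. If $p\ne q$ are not neighbours, then each $x\in X$ satisfies $d(x,p)\ge R/\lambda$ or $d(x,q)\ge R/\lambda$. Hence (15) gives $\big||G|^2-\sum_p|G_p|^2\big|\le(C\varepsilon)^m\phi$ on $X$. Combining this with (16) and (17),
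$$\big||G|^2+e-\tau\phi\big|\le(C\varepsilon)^m\phi\quad\text{on }X.\tag{18}$$
Since $\tau\ge3$, $|e|\le\phi$ and $C\varepsilon\le1$, we get $|G|^2\ge\phi$ on $X$. This proves (ii).

**Step 4: interaction with $F$.** Let $x,z,z'$ be as in (iii). By construction $G_p(z)\perp T_pF(z')$. So (13) and (14) give
$$|\langle G_p(z),F(z')\rangle|=|\langle G_p(z),F(z')-T_pF(z')\rangle|\le(C\varepsilon)^m\,b(z)\,b(p)\,\omega_p(z)^{-4m}\omega_p(z')^m.$$
By (8), $\omega_p(z')\le18\,\omega_p(z)\,\omega_x(z')$ and $b(p)\le2b(z)\omega_p(z)$. Also $b(z)\le2b(x)$. Summing over $p$ with (10) proves (iii), with $C$ in place of $K$.

**Step 5: the new error.** On $X$,
$$e'=\big(|G|^2+e-\tau\phi\big)+2\operatorname{Re}\langle G,F\rangle.$$
By (18) and Step 4, $\|e'\|_\phi\le(C\varepsilon)^m$.

Next put
$$H(z,z')=\langle G(z),G(z')\rangle+\langle G(z),F(z')\rangle+\langle F(z),G(z')\rangle .$$
By (15) and Step 4, $|H|\le C^m\phi(y)$ on each $\Delta(y,1/\lambda)^2$. Since $e'(x)=e(x)+H(x,x)-\tau\phi(x)$, Lemma 6(b) gives, for large $\lambda$,
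$$[e']\le[e]+(C\lambda)^m+\tau[\phi]\le(C\lambda)^m.$$
Finally, Lemma 6(a) gives $[F+G]_\lambda\le[F]_\lambda+[G]_\lambda\le(C\lambda)^m$. This proves (i). ∎

## 6. Proof of Theorem 1

### The iteration

Fix $\varepsilon\le K^{-2}$, depending only on $n$. One more smallness condition, also depending only on $n$, is imposed below. Put
$$m=\max(2n+1,\lceil16s\rceil),\qquad\Lambda=\varepsilon^{-m/(8s)}\ge\varepsilon^{-2},\qquad a_j=\varepsilon^{mj/4},\qquad\lambda_j=\lambda_*\Lambda^j .$$
Then $a_j=(\lambda_j/\lambda_0)^{-2s}$. For a suitable $C_n$, the hypothesis $N\ge C_n(1+s)^n$ implies $N\ge K\varepsilon^{-4n}m^n$.

We construct holomorphic maps $F_j:U\to\mathbb C^N$ and numbers $\sigma_j$ such that $F_j$ and
$$e_j=|F_j|^2-\sigma_j\phi$$
satisfy (13) with $a=a_j$ and $\lambda=\lambda_j$.

Start with $F_0=0$ and $\sigma_0=0$. Given stage $j$, Proposition 7 supplies $G_j$ and $\tau_j$. Set $F_{j+1}=F_j+G_j$ and $\sigma_{j+1}=\sigma_j+\tau_j$, so that $e_{j+1}=e_j'$. Since $K\le\varepsilon^{-1/2}$ and $\varepsilon\Lambda\ge\varepsilon^{-1}$,
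$$a_j^2(K\varepsilon)^m\le a_{j+1}^2,\qquad a_j^2(K\lambda_j)^m\le a_{j+1}^2(\varepsilon\lambda_{j+1})^m,\qquad a_j(K\lambda_j)^m\le a_{j+1}(\varepsilon\lambda_{j+1})^m .$$
Thus (i) gives (13) at stage $j+1$.

By (ii), the series $F_\infty=\sum_jG_j$ converges uniformly on $\overline\Omega$, so its sum is holomorphic in $\Omega$. Also $\sigma_j\to\sigma\in(0,\infty)$ and $e_j\to0$ uniformly. Therefore $F=\sigma^{-1/2}F_\infty$ satisfies $|F|^2=\phi$ on $X$.

### The map is $C^s$

The set $\Omega_{\lambda_j}$ contains the $c\lambda_j^{-2}$-neighbourhood of $\overline\Omega$ in $U$. By (ii) and Cauchy's estimates,
$$\|G_j\|_{C^l(\overline\Omega)}=O(\lambda_j^{2(l-s)})$$
for each fixed integer $l\ge0$, with constants independent of $j$.

Take $l=\lfloor s\rfloor$. The series converges in $C^l(\overline\Omega)$. At two points at distance $h$, the derivatives of order $l$ of its sum differ by at most
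$$O(1)\sum_j\min\big(\lambda_j^{2(l-s)},\,h\lambda_j^{2(l+1-s)}\big)=O(h^{s-l}).$$
Hence $F\in C^s(\overline\Omega)$.

### The map is nowhere smoother

Fix $x\in X$ and let $z(t)=Z_x^{-1}(0,t)$ for small $t\ge0$. By (2), $\rho(z(t))\le-t/2$. For a number $S\ge1$ and large $j$, define
$$f_j(t)=\frac{\langle F_\infty(z(t\lambda_j^{-2})),\,G_j(x)\rangle}{a_j^2\,\phi(x)},\qquad0\le t\le2S .$$
Split $F_\infty=F_j+G_j+\sum_{i>j}G_i$. The three contributions to $f_j(t)$ are estimated as follows.

- By (iii), that of $F_j$ has modulus at most $(K\varepsilon)^m(1+\sqrt t)^m$.
- By (ii), that of $\sum_{i>j}G_i$ has modulus at most $4K^{2m}\varepsilon^{m/4}$.
- By (ii), that of $G_j$ is at least $1$ at $t=0$ and has modulus at most $2K^{2m}e^{-mt/2}$.

Hence
$$|f_j(0)|\ge1-(CS\varepsilon^{1/4})^m,\qquad\max_{[S,2S]}|f_j|\le(Ce^{-S/2})^m+(CS\varepsilon^{1/4})^m .$$
Choose $S$ with $Ce^{-S/2}\le1/12$, and then require $CS\varepsilon^{1/4}\le1/12$. Both choices depend only on $n$, so they can be made before the iteration begins. We obtain
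$$|f_j(0)|\ge\tfrac12,\qquad\max_{[S,2S]}|f_j|\le2\cdot12^{-m}.\tag{19}$$

Suppose that $F$ is $C^{s'}$ near $x$. We may assume $s<s'<\lfloor s\rfloor+1$. By Taylor's formula, $f_j$ differs on $[0,2S]$ from a polynomial of degree at most $m$ by $O(\lambda_j^{-2s'}/a_j)$, which tends to $0$.

Every polynomial $P$ of degree at most $m$ satisfies $|P(0)|\le6^m\max_{[S,2S]}|P|$, by Chebyshev's extremal inequality. Letting $j\to\infty$ in (19) gives $\frac12\le2^{1-m}$. This is false, since $m\ge5$. So $F$ is of exact class $C^s$. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** By the Remmert–Bishop–Narasimhan theorem, the ambient Stein manifold has a holomorphic embedding $\iota$ into $\mathbb C^{2n+1}$. Scale it so that $|\iota|<1$ on $\overline\Omega$. Apply Theorem 1 with $\phi=1-|\iota|^2$ and target dimension $N-2n-1$.

The map $(\iota,F)$ is a holomorphic embedding of $\Omega$ of exact class $C^s$, and it has norm $1$ on $X$. Its squared norm is strictly plurisubharmonic, hence less than $1$ in $\Omega$. So it maps $\Omega$ properly into $\mathbb B^N$.

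Holomorphic functions are harmonic in local holomorphic coordinates. If the boundary value were $C^\infty$ near some point, local regularity for the Dirichlet problem would make the map $C^\infty$ up to the boundary there. This contradicts exactness.

Finally, a rational map is holomorphic near some point of the sphere. So for $\Omega=\mathbb B^n$ our map is not rational. ∎

**Proof of Theorem 3.** Theorem 2 with $s=k+\frac12$ gives $N(n,k)\le C_nk^n$. It also gives $k(n,N)>k$ whenever $N\ge C_nk^n$. This proves $k(n,N)\ge c_nN^{1/n}$ for large $N$. For the finitely many remaining $N>n$, use $k(n,N)\ge1$ from [Do] and decrease $c_n$. The upper bound for $k(n,N)$ is [F2].

It remains to bound $N=N(n,k)$ from below. Near $0$, write the boundary of the ball $\{|\zeta|^2+|w|^2<\operatorname{Re}w\}$ as $\operatorname{Re}w=h_0(\xi)$, where $\xi=(\zeta,\operatorname{Im}w)$. Let $V$ be the space of real polynomials in $\xi$ of degree at most $k$ that vanish at $0$. For each small $g\in V$, a cut-off perturbation of the ball gives a smooth strongly convex domain $D_g$ whose boundary near $0$ is $\operatorname{Re}w=h_0+g$.

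Take a proper holomorphic map $D_g\to\mathbb B^N$ of class $C^k(\overline{D_g})$. Its Taylor polynomial $P$ of order $k$ at $0$ is holomorphic. By the Hopf lemma, $\partial_{\operatorname{Re}w}|P|^2(0)\ne0$.

For any holomorphic polynomial map $P$ of degree at most $k$ with this property, the equation $|P|^2=|P(0)|^2$ defines a graph $\operatorname{Re}w=h_P(\xi)$ near $0$. The $k$-jet of $h_P$ depends smoothly on $P$. For the Taylor polynomial above, $|P|^2=1+o(|\xi|^k)$ on $\partial D_g$. Hence $h_P$ and $h_0+g$ have the same $k$-jet.

Thus the image of the smooth map $P\mapsto j_0^kh_P$ contains a nonempty open subset of $V$. Comparing real dimensions gives
$$2N\binom{k+n}{n}\ge\binom{k+2n-1}{2n-1}-1 .$$
Therefore $N\ge c_nk^{n-1}$. ∎
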